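\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
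\newcommand{\bK}{\mathbf{K}}
\newcommand{\Lloc}{L^1_{\mathrm{loc}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Algebraic combinations of holonomic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ritt proved in 1929 that entire roots and entire quotients of exponential sums are exponential sums. We extend the first theorem to the solutions of arbitrary linear differential equations on an algebraic curve, with no restriction on the singularities. A meromorphic function that is algebraic over holonomic functions is a quotient of two of them, and it is holonomic if its equation is monic. The proof uses multisummation and Kawamata's theorem on ramified covers of tori to remove the levels of an irregular singularity one at a time. Ritt's second theorem fails when several levels are present. We determine how it fails for exponential polynomials of arbitrary order: the denominator of an entire quotient is a polynomial times a product of sines of polynomials. This follows from a power-saving bound for common zeros.
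\end{abstract}

\maketitle

\section{Introduction}
\label{S1}

Fix a connected nonsingular affine curve $X$ over $\C$, with function field $K$. A meromorphic germ at a point of $X$ is \emph{holonomic} if it solves a nonzero homogeneous linear differential equation with coefficients in $K$. The holonomic germs at a given point form a ring. This ring is not closed under roots or quotients. For instance, $\sqrt{\sin z}$ and $1/\sin z$ have infinitely many singularities, while a differential equation has only finitely many.

For exponential sums $\sum c_j e^{\lambda_j z}$, such singularities are the only obstruction. Ritt proved that an entire solution of a monic algebraic equation whose coefficients are exponential sums is an exponential sum \cite{RittA}, and that so is an entire quotient of two exponential sums \cite{RittZ}. This paper is about the following problem.
\begin{center}
\emph{Do Ritt's theorems hold for holonomic functions?}
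\end{center}
We answer this completely, and affirmatively, for the first theorem. The second is false in general, and we find its correct form for exponential polynomials of arbitrary order.

\subsection*{Algebraic equations}
A \emph{meromorphic function on $X$} will always be single-valued. It may have essential singularities at the punctures of $X$, and its poles may accumulate there. Our main result is the following.

\begin{theorem}
\label{T1.1}
Let $h$ be a meromorphic function on $X$. Suppose that, near some point of $X$,
\[
  f_0\,h^n+f_1\,h^{n-1}+\dots+f_n=0,
\]
where $f_0\ne0,f_1,\dots,f_n$ are holonomic germs. Then $h$ is a quotient of two holonomic germs. If $f_0=1$, then $h$ is holonomic.
\end{theorem}

The coefficients may be multivalued, and their equations may have any number of irregular singularities, of any type.

\begin{corollary}
\label{C1.1}
Let $f$ be holomorphic on $X$ and holonomic. If all but finitely many zeros of $f$ have multiplicity divisible by $d$, then $f^{1/d}$ is holonomic.
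\end{corollary}

\subsection*{Division}
At an irregular singularity, a holonomic function is built from exponentials $e^{q(z)}$ of polynomials. The degrees of the polynomials that occur are the \emph{levels}. Different levels can resonate, as in the familiar entire function
\begin{equation}
\label{E11}
  \frac{\sin \pi z^2}{\sin \pi z},
\end{equation}
which is not holonomic (Example~\ref{Ex6.1}). So the last assertion of Theorem~\ref{T1.1} needs a monic equation even when $h$ is entire.

By an \emph{exponential polynomial} we mean a finite sum $\sum p_j(z)e^{q_j(z)}$ with $p_j,q_j\in\C[z]$. For these functions, the denominator in \eqref{E11} is typical.

\begin{theorem}
\label{T1.2}
Let $h$ be an entire function which is a quotient of exponential polynomials or, more generally, is algebraic over the field that they generate. Then
\[
  h=\frac{f}{p\,\sin q_1\cdots\sin q_l},
\]
where $f$ is an exponential polynomial, $l\ge0$, and $p,q_1,\dots,q_l\in\C[z]$.
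\end{theorem}

This rests on a bound for common zeros, in which the order of one of the two functions is unrestricted.

\begin{theorem}
\label{T1.3}
Let $\Lambda\subset z\C[z]$ be a finitely generated group, and let $f,g$ be coprime elements of the Laurent polynomial ring $\C(z)[e^\Lambda]$. Suppose that the exponents of $g$ have degree at most $k$, and that $g$ has no factor $e^q-c$ with $0\ne q\in\Lambda$ and $c\in\C^\times$. Then, for every $\varepsilon>0$, the functions $f$ and $g$ have $O(r^{k/2+\varepsilon})$ common zeros in $|z|\le r$.
\end{theorem}

The exponent $k/2$ is attained for every even $k$ (Example~\ref{Ex6.2}). We do not determine the denominators of entire quotients of general holonomic functions; see the Remark in Section~\ref{S6}.

\subsection*{Relation to earlier work}
Shields \cite{Shields} extended Ritt's division theorem to sums with polynomial coefficients and linear exponents. Guo, Sun and Wang \cite{GSW} proved that an entire $d$-th root of an exponential polynomial of any order is an exponential polynomial. No Stokes phenomenon occurs in these results. For $E$-functions, whose equations have a single level, Fischler and Rivoal \cite{FR} obtained partial results on roots and on Jossen's conjecture about entire quotients. We do not consider the arithmetic side of those questions. The theorems of Harris and Sibuya \cite{HS} and Singer \cite{Singer} go in the opposite direction: they assume that a reciprocal or an algebraic combination is holonomic, and describe the functions involved.

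Two ideas in the proof of Theorem~\ref{T1.1} come from the work of Noguchi, Winkelmann and Yamanoi \cite{NWY} on entire curves in covers of semi-abelian varieties. One is to compare ramification with multiple zeros, and the other is to apply Kawamata's theorem \cite{Kawamata}. Our Lemma~\ref{L3.2} is a sectorial counterpart of the estimates for common zeros in \cite{LW}, with a different proof. Those global results do not apply here, because the coefficients of the exponentials have small growth only in sectors, and these sectors are too narrow for the lower levels. Section~\ref{S4.2} overcomes this difficulty. The proof of Theorem~\ref{T1.3} follows the strategy of Pila and Zannier \cite{PZ} and adapts an argument of Ax \cite{Ax}.

\subsection*{Organization of the paper}
Section~\ref{S2} recalls the facts about Picard--Vessiot rings, summation and covers of tori that we use. Section~\ref{S3} studies growth and zeros at one level. Theorem~\ref{T1.1} is proved in Section~\ref{S4}, and Theorems~\ref{T1.2} and~\ref{T1.3} in Section~\ref{S5}. Section~\ref{S6} shows by examples that the statements are sharp.

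\subsection*{Notation and conventions}
We freely remove finitely many points from $X$ and pass to finite covers. Neither operation affects holonomicity. Sectors lie on the Riemann surface of $\log z$. We write $\cO$ (resp., $\cM$) for the ring of functions that are holomorphic (resp., meromorphic) on that surface for all sufficiently large $|z|$. A \emph{lattice} is a finitely generated free abelian group. For a ring $A$ and a lattice $\Lambda\subset z\C[z]$, the group ring $\bigoplus_{\chi\in\Lambda}Ae^\chi$ is denoted by $A[e^\Lambda]$.

\section{Preliminaries}
\label{S2}

This section states the standard results on which the proof of Theorem~\ref{T1.1} depends, and draws two consequences from them.

\subsection{Picard--Vessiot rings}
\label{S2.1}
Let $Y$ be a fundamental matrix, on the universal cover of $X$, of a linear system over $K$ with no singularity in $X$. Its Picard--Vessiot ring is $R=K[Y,1/\det Y]$. Let $L=\Frac R$, and let $G$ be the differential Galois group. Any finite set of holonomic germs lies in such a ring. We use the following facts \cite[Chapter~1]{vdPS}.

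\begin{enumerate}
\item[(P1)] $R$ has no differential ideals other than $0$ and $R$, and it consists of all the holonomic elements of $L$. The scheme $\Spec R$ is a $G$-torsor over $K$, so $R$ is regular.
\item[(P2)] If $R\subseteq\widetilde R$ are Picard--Vessiot rings over $K$, then $\Spec\widetilde R\to\Spec R$ is a torsor under the kernel of $\widetilde G\to G$. In particular, it is smooth and surjective.
\item[(P3)] After a finite extension of $K$, the group $G$ is connected and $R\cong K\otimes\C[G]$.
\end{enumerate}

In the situation of (P3) we call $R$ \emph{split}. A split ring has finite divisor class group, and its units are the products of elements of $K^\times$ and characters of $G$ \cite{FI}.

\begin{lemma}
\label{L2.1}
Let $R$ be split, and let $R'$ be a ring of meromorphic germs which is finite and \'etale over $R$. Then every element of $R'$ is holonomic.
\end{lemma}

\begin{proof}
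The Lie algebra $\mathfrak g$ of $G$ acts on $R$ by $K$-derivations that commute with differentiation, and this action extends uniquely to $R'$. Over $\overline K$, each component of $\Spec R'$ is obtained from an isogeny onto $G$. Hence every $y\in R'$ lies in a finite-dimensional $\mathfrak g$-stable complex vector space. The monic differential operator with this solution space is unique, so its coefficients are killed by $\mathfrak g$. They are therefore algebraic over $K$, and $y$ is holonomic.
\end{proof}

\subsection{Summation at a puncture}
\label{S2.2}
Fix a puncture of $X$ and a local parameter $t\in K$ there. For a suitable root $z=t^{-1/p}$, the system has a formal fundamental matrix $\widehat H z^{\Xi}e^{Q}$. Here $\widehat H$ is invertible over $\C((z^{-1}))$, the matrix $Q$ is diagonal with entries $q_i\in z\C[z]$, and $\Xi$ is a constant matrix commuting with $Q$. Let
\[
  \cA\subset\C((z^{-1}))[\,z^\alpha\ (\alpha\in\C),\ \log z\,]
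\]
be the $K(z)$-algebra generated by the entries of $\widehat H^{\pm1}$ and $z^{\pm\Xi}$. Let $\Lambda\subset z\C[z]$ be any lattice containing the $q_i$, and put $\cR=\cA[e^\Lambda]$.

For $d\in\R$, let $M_d$ be the semigroup of nonzero $\chi\in\Lambda$ whose leading term is real and negative on the ray $\arg z=d$. The direction $d$ is \emph{singular} if some $q_i-q_j$ lies in $M_d$. The singular directions form a discrete set.

In every other direction, $\widehat H$ is multisummable. Summation is a homomorphism of differential algebras, and the Stokes matrix $C_d$ at a singular direction differs from the identity only in entries $(i,j)$ with $q_i-q_j\in M_d$; see \cite[Chapters~7 and~8]{vdPS}. Thus, for nonsingular $\theta$, we have a differential embedding
\[
  S_\theta:\ \cR\to\cO
\]
which is the identity on $K(z)$, on the entries of $z^\Xi$ and on the exponentials. It has the following properties.

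\begin{enumerate}
\item[(S1)] $S_\theta$ is constant between consecutive singular directions. There is $\eta>0$, independent of $\theta$, such that $S_\theta(a)$ is asymptotic to $a$ in $|\arg z-\theta|<\eta$ for all $a\in\cA$.
\item[(S2)] The image of $S_\theta$ is the ring $\widetilde R=K(z)[Y^{\pm1},z^{\pm\Xi},e^\Lambda]$, which does not depend on $\theta$. It is a Picard--Vessiot ring over $K(z)$.
\item[(S3)] At a singular direction, $S_{d+}=S_{d-}\circ\sigma_d$. The automorphism $\sigma_d$ fixes the exponentials, and
\[
  \sigma_d^{\pm1}(a)\in a+\sum_{\chi\in M_d}\cA\,e^\chi\qquad(a\in\cA).
\]
\end{enumerate}

Property (S3) follows from $\sigma_d(\widehat H)=\widehat Hz^\Xi e^QC_d\,e^{-Q}z^{-\Xi}$.

For $k\ge0$, put $\Lambda_k=\{\chi\in\Lambda:\deg\chi\le k\}$ and $\cR_k=\cA[e^{\Lambda_k}]$. Define $\sigma_{d,k}$ on $\cA$ by discarding the terms with $\deg\chi>k$ in (S3), and let it fix the exponentials. A sum of two elements of $M_d$ has degree at most $k$ only if both do. Hence $\sigma_{d,k}$ is a differential automorphism of $\cR$, whose inverse is the truncation of $\sigma_d^{-1}$. It preserves $\cR_k$, and
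\begin{equation}
\label{E21}
  \sigma_d(a)-\sigma_{d,k}(a)\in\sum_{\chi\in M_d,\ \deg\chi>k}\cA\,e^\chi\qquad(a\in\cR_k).
\end{equation}

\subsection{Ramified covers of tori}
\label{S2.3}
Let $F$ be a field of characteristic zero, $\Gamma$ a lattice, and $T=\Spec F[\Gamma]$. A linear form $\lambda:\Gamma\to\R$ defines a valuation of $F(T)$ by $\nu_\lambda(\sum a_\gamma t^\gamma)=\min\{\lambda(\gamma):a_\gamma\ne0\}$.

We use Kawamata's theorem \cite[Theorems~26 and~27]{Kawamata}: if a normal variety is finite and surjective over a torus, then its logarithmic Kodaira dimension is nonnegative, and it is zero only if the map is \'etale.

\begin{lemma}
\label{L2.2}
Let $W$ be the normalization of $T$ in a finite extension $\kappa'$ of $F(T)$, and suppose that $W\to T$ is not \'etale. Let $\lambda_0:\Gamma\to\R$ be injective. Then there is a nonzero $u\in\kappa'$, regular on the \'etale locus of $W$, whose minimal equation $u^m+p_1u^{m-1}+\dots+p_m=0$ over $F(T)$ satisfies
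\[
  \nu_\lambda(p_i)\ge0\quad\text{for all }\lambda,\qquad \nu_{\lambda_0}(p_i)>0\qquad(1\le i\le m).
\]
\end{lemma}

\begin{proof}
Regard $W$ as a variety over the algebraic closure of $F$ in $\kappa'$. Let $\omega$ be the pullback of an invariant volume form on $T$. By Kawamata's theorem, a resolution of $W$ carries a logarithmic pluricanonical form $v\,\omega^{\otimes j}$ with $v$ transcendental over $F$. The function $v$ is regular on the \'etale locus, since $\omega$ does not vanish there.

Let $\lambda\ne0$ be rational. Every extension of $\nu_\lambda$ to $\kappa'$ is divisorial. Along it, $\omega$ has a pole of order exactly one, while $v\,\omega^{\otimes j}$ has a pole of order at most $j$. So $v$ is integral at all these valuations, and the coefficients of its minimal polynomial $P$ have $\nu_\lambda\ge0$. By continuity this holds for all real $\lambda$.

The residue field of $\nu_{\lambda_0}$ is $F$. Let $\overline P\in F[x]$ be the reduction of $P$, and put $u=\overline P(v)$. Then $u\ne0$, and $u$ is regular and integral wherever $v$ is. Since $u=(\overline P-P)(v)$, it has positive value at every extension of $\nu_{\lambda_0}$.
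\end{proof}

\section{Growth and zeros at one level}
\label{S3}

We keep the notation of Section~\ref{S2.2} and fix $k\ge1$. The aim is to show that a function like the one in Lemma~\ref{L2.2} has very few poles when it is realized as a meromorphic function of $z$.

Write $\Lambda_k=\Lambda_{k-1}\oplus\Gamma$, and put
\[
  F=\Frac\cR_{k-1},\qquad T=\Spec F[e^\Gamma],\qquad \kappa=F(T)=\Frac\cR_k .
\]
Let $c(\chi)$ be the coefficient of $z^k$ in $\chi\in\Lambda_k$. The map $c$ is injective on $\Gamma$.

\subsection{Indicators}
\label{S3.1}
For nonzero $a=\sum a_\chi e^\chi\in\cR_k$, with $a_\chi\in\cA$, put
\[
  I_a(z)=\max\{\re(c(\chi)z^k):a_\chi\ne0\}.
\]

\begin{definition}
\label{D1}
A differential embedding of $\C$-algebras $S:\cR_k\to\cO$ is \emph{adapted} to an open sector $\Sigma$ if, for all nonzero $a\in\cR_k$,
\[
  r^{-k}\log|S(a)(rz)|\longrightarrow I_a(z)\quad\text{in }\Lloc(\Sigma)\quad\text{as }r\to\infty .
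\]
\end{definition}

Recall that a sequence of subharmonic functions on a domain, locally bounded above, either tends to $-\infty$ locally uniformly or has a subsequence converging in $\Lloc$ \cite[Theorem~4.1.9]{Hormander}.

\begin{lemma}
\label{L3.1}
\begin{enumerate}
\item[$(a)$] $S_\theta$ is adapted to the sector $|\arg z-\theta|<\eta$.
\item[$(b)$] If $b=\sigma_{d,k}^{\pm1}(a)$, then $I_b=I_a$ in the sector $|\arg z-d|<\pi/2k$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$ The functions $r^{-k}\log|S_\theta(a)(rz)|$ are subharmonic and locally bounded above. So it suffices to identify the limit away from finitely many rays. We may thus assume that one exponential $e^\chi$ occurring in $a$ exceeds the others by a factor $e^{\epsilon|z|}$.

Among the monomials $z^\gamma(\log z)^j$ of $a_\chi$, select those with the largest $\re\gamma=\rho$, and among these the ones with the largest $j=l$. By (S1), locally uniformly in $z$,
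\[
  \frac{S_\theta(a)(rz)\,e^{-\chi(rz)}}{r^\rho(\log r)^l}=z^\rho\sum_\beta c_\beta\,r^{i\beta}z^{i\beta}+o(1),
\]
where the sum is finite, $\beta\in\R$ and $c_\beta\ne0$. The main term stays in a compact family of nonzero holomorphic functions. Hence the logarithm of the modulus of the left side is bounded in $\Lloc$, and the limit is $\re(c(\chi)z^k)=I_a(z)$.

$(b)$ By continuity, we may assume that the maximum defining $I_a(z)$ is attained at a single value $c_0$ of $c(\chi)$. Let $a_0$ be the corresponding part of $a$. Every $\chi\in M_d$ of degree $k$ has $\re(c(\chi)z^k)<0$. So the part of $b$ with coefficient $c_0$ is $\sigma_{d,k-1}^{\pm1}(a_0)\ne0$, and all other parts of $b$ give smaller values.
\end{proof}

\subsection{Common zeros}
\label{S3.2}
Let $S$ be adapted to $\Sigma$. Rescale the zeros of $S(a)$ by $1/r$ and give each the mass $r^{-k}$, counting multiplicities. Taking Laplacians in Definition~\ref{D1}, we see that these measures converge to $\Delta I_a/2\pi$. The limit is carried by finitely many rays.

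We call an effective divisor \emph{sparse} if its rescaled measures tend to zero in $\Sigma$. For example, the zeros of $S(b)$ are sparse for nonzero $b\in\cR_{k-1}$.

\begin{lemma}
\label{L3.2}
If $f,g\in\cR_k$ are coprime in $F[e^\Gamma]$, then the greatest common divisor of the zero divisors of $S(f)$ and $S(g)$ is sparse.
\end{lemma}

\begin{proof}
Let $\mu$ be a limit of the rescaled measures. Then $2\pi\mu\le\Delta I_a$ for every nonzero $a\in f\cR_k+g\cR_k$. In particular, $\mu$ is carried by finitely many rays, and it suffices to show that a given ray $\arg z=\psi$ has no mass.

Let $s=\rk\Gamma$ and $\epsilon>0$. The ring $F[e^\Gamma]/(f,g)$ is zero or has dimension at most $s-2$. So the $N^s$ monomials in a box of side $N$ span a subspace of dimension $O(N^{s-2})$ in it. On this box, $\im(c(\chi)e^{ik\psi})$ ranges over an interval of length $O(N)$. Hence some subinterval of length $\epsilon$ contains its values on at least a constant times $\epsilon N^{s-1}$ monomials. For large $N$, these monomials are linearly dependent modulo $(f,g)$.

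Clearing denominators gives a nonzero $a\in f\cR_k+g\cR_k$ on whose exponents $\im(c(\chi)e^{ik\psi})$ varies by at most $\epsilon$. The derivative of $\theta\mapsto I_a(e^{i\theta})$ then jumps by at most $k\epsilon$ at $\psi$. So the $\mu$-mass of any compact segment of the ray is $O(\epsilon)$, and it must vanish.
\end{proof}

\subsection{Algebraic functions}
\label{S3.3}
Let $\kappa'$ be a finite extension of $\kappa$, and let $W$ be the normalization of $T$ in $\kappa'$.

\begin{proposition}
\label{P3.1}
Suppose that $S$ is adapted to $\Sigma$ and extends to a field embedding $\iota:\kappa'\to\cM$. For nonzero $u\in\kappa'$, put $U_r(z)=r^{-k}\log|\iota(u)(rz)|$.
\begin{enumerate}
\item[$(a)$] Every sequence $r\to\infty$ has a subsequence along which $U_r$ converges in $\Lloc(\Sigma)$.
\item[$(b)$] If $u$ is regular on the \'etale locus of $W\to T$, then every such limit is subharmonic.
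\end{enumerate}
\end{proposition}

\begin{proof}
$(a)$ After multiplying $u$ by an element of $\cR_k$, we may assume that its minimal polynomial has coefficients in $\cR_k$. Then $\iota(u)$ is holomorphic. The usual upper and lower bounds for the roots of a polynomial show that $U_r$ is locally bounded above and bounded in $\Lloc$. The claim follows by compactness.

$(b)$ It suffices to show that the poles of $\iota(u)$ are sparse. Let $g\in\cR_k$ be a squarefree equation of the branch divisor in $T$.

We first check that $g$ is coprime to its derivative $g'$. Otherwise an irreducible factor $p$ of $g$ divides $p'$. The exponents of $p'$ are among those of $p$, so $p'/p\in F$. The ratio of two distinct terms of $p$ then has derivative zero. This is impossible, since the constants of $\kappa$ are the complex numbers.

Next we spread out. Choose a smooth finitely generated $\C$-algebra $B$ with fraction field $F$, obtained from a finitely generated subalgebra of $\cR_{k-1}$ by inverting one element $b$. Let $B'$ be the normalization of $B[e^\Gamma]$ in $\kappa'$. With a suitable choice of $b$, we have $g\in B[e^\Gamma]$, the cover $\Spec B'$ is \'etale outside $g=0$, and $u$ is regular on its \'etale locus. Some element $(bg)^Mu$ is then integral over $\cR_k$, so at each point with $|z|$ large
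\begin{equation}
\label{E31}
  -\ord\iota(u)\le M\bigl(\ord S(b)+\ord S(g)\bigr).
\end{equation}

Near a point $z_0$ with $S(b)(z_0)\ne0$, the embedding $\iota$ defines a holomorphic map to $\Spec B'$. Suppose that $S(g)$ has a simple zero at $z_0$. Then $dg\ne0$ at the image of $z_0$ in $\Spec B[e^\Gamma]$. A normal cover branched only along a smooth divisor has the local analytic form $y^e=g$. Since the zero is simple, $e=1$. So $z_0$ maps to the \'etale locus and is not a pole of $\iota(u)$.

Thus the poles lie among the zeros of $S(b)$ and the multiple zeros of $S(g)$. By \eqref{E31}, their orders are at most
\[
  2M\bigl(\ord S(b)+\min\{\ord S(g),\ord S(g')\}\bigr).
\]
Now apply Lemma~\ref{L3.2}.
\end{proof}

\section{The branch divisor}
\label{S4}

In this section we prove Theorem~\ref{T1.1}. The function $h$ defines a finite cover of the spectrum of a Picard--Vessiot ring. We choose an equation $g$ of its branch divisor, and show that only one exponential occurs in $g$ at each puncture. This will force $g$ to be a unit.

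\subsection{Choice of the ring}
\label{S4.1}
Among the Picard--Vessiot fields $L$ over which $h$ is algebraic, choose one for which $n=[L(h):L]$ is least. Here we allow finite extensions of $K$ and analytic continuation. By (P3), we may assume that its ring $R$ is split.

The height one primes of $R$ that ramify in $L(h)$ form a divisor, possibly zero. Choose $g\in R$ whose divisor is a positive multiple of it. By purity of the branch locus, the normalization of $R[1/g]$ in $L(h)$ is \'etale.

\begin{lemma}
\label{L4.1}
The monodromy group of $X$ multiplies $g$ by constants.
\end{lemma}

\begin{proof}
A monodromy transformation $\gamma$ preserves $R$ and fixes $h$, so it permutes the ramified primes. Hence $\gamma g=vg$ for a unit $v$ of $R$. By the description of the units, $\gamma v\in\C^\times v$. It follows that $\gamma^jg\in\C^\times v^jg$ for all $j\ge0$. These functions span a finite-dimensional complex vector space, because $g$ is holonomic. So $v$ is constant.
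\end{proof}

Now fix a puncture. In Section~\ref{S2.2}, take $\Lambda=\frac1{n!}\Lambda^0$, where $\Lambda^0$ is generated by the entries of $Q$. Put $\cL=\Frac\widetilde R$ and $\cL'=\cL(h)\subset\cM$.

By the minimality of $n$, we have $\cL'=\cL\otimes_LL(h)$. The map $\Spec\widetilde R\to\Spec R$ is smooth by (P2), applied over $K(z)$, and normalization commutes with smooth base change. Hence
\begin{equation}
\label{E41}
  \text{the branch locus of $\cL'$ over $\widetilde R$ is exactly $\{g=0\}$.}
\end{equation}

\subsection{Removing one level}
\label{S4.2}
For nonsingular $\theta$, write $g_\theta=S_\theta^{-1}(g)\in\cR$. The main step of the proof is the following.

\begin{theorem}
\label{T4.1}
Let $k\ge1$. Suppose that, for every nonsingular $\theta$, the element $g_\theta$ is an exponential times an element of $\cR_k$. Then the same holds with $\cR_{k-1}$ in place of $\cR_k$.
\end{theorem}

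We assume the hypothesis for the rest of this subsection and use the notation of Section~\ref{S3}. Write $\Lambda=\Lambda_k\oplus\Gamma'$. Let $E_\theta$ be the algebraic closure of $S_\theta(\kappa)$ in $\cL'$.

\begin{lemma}
\label{L4.2}
We have $\cL'=E_\theta(e^{\Gamma'})$.
\end{lemma}

\begin{proof}
The ring $S_\theta^{-1}(R)$ is contained in $\kappa[e^{n!\,\Gamma'}]$, and $g_\theta$ is a unit there. So our \'etale cover of $\Spec R[1/g]$ induces an \'etale cover of degree $n$ of the torus $\Spec\kappa[e^{n!\,\Gamma'}]$. Its geometric monodromy is a homomorphism from a lattice to the symmetric group $S_n$. This becomes trivial on the pullback to $\Spec\kappa[e^{\Gamma'}]$. Each component of the pullback therefore comes from a finite extension of $\kappa$.
\end{proof}

The fields $E_\theta$ may change at a singular direction $d$. The next lemma compares the fields $E_{d-}$ and $E_{d+}$ on the two sides.

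Choose a direction $\psi$ with $|\psi-d|<\eta$ on which the leading term of every nonzero $\chi\in\Gamma'$ has nonzero real part. This excludes only countably many directions. Call $w\in\cM$ \emph{negligible} if $r^{-k}\log|w(rz)|\to-\infty$ locally in measure in some open sector containing the ray $\psi$.

\begin{lemma}
\label{L4.3}
For each $e\in E_{d-}$ there is a unique $e_+\in E_{d+}$ such that $e-e_+$ is negligible. The map $e\mapsto e_+$ is a field embedding, and it sends $S_{d-}(\sigma_{d,k}a)$ to $S_{d+}(a)$ for $a\in\cR_k$. There is a similar embedding in the opposite direction.
\end{lemma}

\begin{proof}
Call $w$ \emph{tame} if $r^{-k}\log|w(rz)|$ is bounded in $\Lloc$ near the ray $\psi$. By Proposition~\ref{P3.1}$(a)$, the nonzero elements of $E_{d-}$ and $E_{d+}$ are tame. Tame functions are not negligible, which gives uniqueness. Negligible functions are closed under sums and under multiplication by tame functions.

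In a nonzero element of $E_{d+}[e^{\Gamma'}]$, one exponential exceeds the others by a factor $\exp(\epsilon|z|^{k+1})$ near the ray $\psi$. So, by Lemma~\ref{L4.2}, every nonzero $e\in\cL'$ can be written as $e_+e^\chi(1+w)$ with $e_+\in E_{d+}^\times$, $\chi\in\Gamma'$ and $w$ negligible. If $e$ is tame, then $\chi=0$. This gives existence, and uniqueness shows that the map respects sums and products.

Finally, $S_{d+}(a)-S_{d-}(\sigma_{d,k}a)$ is negligible by (S1), (S3) and \eqref{E21}. The argument is symmetric in the two sides.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4.1}]
Suppose that the conclusion fails at $\theta_0$. We will construct a subharmonic function that decreases too fast in a sector of opening greater than $\pi/k$.

Put $\lambda_\theta(\chi)=-\re(c(\chi)e^{ik\theta})$. After moving $\theta_0$ slightly, we may assume that $\lambda_{\theta_0}$ is injective on $\Gamma$. Regard $\kappa'=E_{\theta_0}$ as an extension of $\kappa$ by means of $S_{\theta_0}$. By assumption, $g_{\theta_0}$ is an exponential times a nonunit of $F[e^\Gamma]$. By \eqref{E41} and Lemma~\ref{L4.2}, the normalization of $T$ in $\kappa'$ is therefore not \'etale. Let $u\in\kappa'$ be given by Lemma~\ref{L2.2}, with $\lambda_0=\lambda_{\theta_0}$.

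Choose $\delta>0$ smaller than the distance from $\theta_0$ to the singular directions, and put
\[
  \Sigma=\{\,|\arg z-\theta_0|<\pi/2k+\delta\,\}.
\]
The singular directions cut $\Sigma$ into finitely many pieces. Number them consecutively so that piece $0$ contains $\theta_0$, and choose a direction $\theta_j$ inside piece $j$. Define automorphisms $\tau_j$ of $\cR_k$ by
\[
  \tau_0=\mathrm{id},\qquad \tau_j=\sigma_{d,k}\circ\tau_{j+1}
  \quad\text{when $d$ separates pieces $j$ and $j+1$}.
\]
Put $S_j=S_{\theta_j}\circ\tau_j$. Let $\Sigma_j$ be a small sectorial neighbourhood in $\Sigma$ of the closure of piece $j$. By the choice of $\delta$, every direction of $\Sigma_j$ is at distance less than $\pi/2k$ from each singular direction involved in $\tau_j$. By Lemma~\ref{L3.1}, $S_j$ is adapted to $\Sigma_j$.

Start with the identity $\iota_0:\kappa'\to E_{\theta_0}$. Lemma~\ref{L4.3} successively gives embeddings $\iota_j:\kappa'\to E_{\theta_j}$ extending $S_j$, such that $\iota_{j+1}(u)-\iota_j(u)$ is negligible along a ray $\psi_j$. We take $\psi_j$ in $\Sigma_j\cap\Sigma_{j+1}$, very close to the singular direction between the two pieces.

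By Proposition~\ref{P3.1}, along a common sequence $r\to\infty$ the functions $r^{-k}\log|\iota_j(u)(rz)|$ converge in $\Lloc(\Sigma_j)$ to subharmonic functions $U_j$. Negligibility implies that $U_j=U_{j+1}$ in a sector around $\psi_j$. Gluing along these rays gives a subharmonic function $U\not\equiv-\infty$ on $\Sigma$.

Let $p_i$ be the coefficients of the minimal equation of $u$. Then $|\iota_j(u)|\le2\max_i|S_j(p_i)|^{1/i}$. Since $S_j$ is adapted, this gives
\[
  U(z)\le-|z|^k\min_i\frac{\nu_{\lambda_\theta}(p_i)}{i},\qquad\theta=\arg z .
\]
By Lemma~\ref{L2.2}, we have $U\le0$ on $\Sigma$, and $U\le-\epsilon|z|^k$ in a sector around $\theta_0$.

Map $\Sigma$ onto the right half-plane by $w=(e^{-i\theta_0}z)^{k'}$. Here $k'<k$. For large real $x$, we have $-U\ge\epsilon'x^{k/k'}$ on a disc with centre $x$ and radius proportional to $x$. The Green function $G(w,x)=\log|(w+x)/(w-x)|$ is bounded on the boundary of this disc, uniformly in $x$. By the maximum principle, outside the disc,
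\[
  -U(w)\ge\epsilon''x^{k/k'}G(w,x).
\]
For fixed $w$, we have $G(w,x)\sim2\re(w)/x$. Letting $x\to\infty$ gives $U\equiv-\infty$, a contradiction.
\end{proof}

\subsection{Proof of the main theorem}
\label{S4.3}

\begin{proof}[Proof of Theorem~\ref{T1.1}]
At any puncture, the hypothesis of Theorem~\ref{T4.1} holds trivially for large $k$. By descending induction, $g_\theta\in\cA\,e^\chi$ for some $\chi$. By (S3), $\chi$ does not depend on $\theta$. So $ge^{-\chi}$ has polynomial growth in every sector of finite opening.

By Lemma~\ref{L4.1}, the function $z^{-\alpha}ge^{-\chi}$ is single-valued in $z$ for some $\alpha\in\C$. It is therefore meromorphic at $z=\infty$. Thus the single-valued function $g'/g$ is meromorphic at every puncture, and so it belongs to $K$. Then $gR$ is a differential ideal, and $g$ is a unit by (P1).

The normalization of $R$ in $L(h)$ is now \'etale. By Lemma~\ref{L2.1}, $h$ is a quotient of holonomic germs. If $f_0=1$, take a Picard--Vessiot ring containing these two germs and all the $f_i$. It is regular, hence integrally closed, so it contains $h$.
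\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1.1}]
Remove the exceptional zeros from $X$. Then $f^{1/d}$ is locally holomorphic and has finite monodromy. It is single-valued on a finite unramified cover, which is algebraic by Riemann's existence theorem. Apply Theorem~\ref{T1.1} on that cover.
\end{proof}

\section{Division of exponential polynomials}
\label{S5}

We now prove Theorems~\ref{T1.3} and~\ref{T1.2}. Lemma~\ref{L3.2} is not sufficient for this, because the numerator may have higher level than the denominator. Instead, we turn common zeros into integer points of a definable set and count those points.

Fix a closed sector $\Sigma$ of finite opening. Let $\bK$ be the algebraic closure of $\C(z)$, realized by germs at infinity on $\Sigma$. Let $\Lambda\subset z\C[z]$ be a lattice with basis $q_1,\dots,q_s$, and put $T=\Spec\bK[e^\Lambda]$. We write $t^\chi$ for the character of $T$ corresponding to $\chi$, and define $\Lambda_k$ as before. The functions $e^\chi$ are linearly independent over $\bK$.

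\subsection{Resonant cosets}
\label{S5.1}
A coset of a subtorus of $T$ is given by equations $t^\chi=w_\chi\in\bK^\times$, where $\chi$ runs over a saturated sublattice $\Lambda'\subseteq\Lambda$. We call $\Lambda'$ the lattice of the coset.

\begin{definition}
\label{D2}
The coset is \emph{resonant} if $\rk\Lambda'\ge2$ and the functions $\chi'-w_\chi'/w_\chi$, for $\chi\in\Lambda'$, have primitives $M_\chi$ that generate a field of transcendence degree one over $\C$.
\end{definition}

For example, $e^{2\pi iz}=e^{2\pi iz^2}=1$ is a resonant coset.

We need the following fact \cite[Lemma~4]{Ax}. Suppose that $dv+\sum c_l\,dv_l/v_l=0$ in $\Omega_{\Phi/\bK}$ for a field extension $\Phi/\bK$, where the $c_l\in\C$ are linearly independent over $\Q$. Then $v$ and all the $v_l$ belong to $\bK$.

\begin{lemma}
\label{L5.1}
Let $V\subset T$ be closed of codimension at least two. Let $m_1,\dots,m_s$ be the coordinates on a smooth germ of an algebraic subvariety of $\C^s$ of dimension $d\ge1$. Let $\zeta$ be holomorphic on this germ, with $d\zeta\ne0$. Embed $\bK$, with $z\mapsto\zeta$, in an algebraic closure $\Phi$ of the field of meromorphic germs. Suppose that the point $t$ with coordinates
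\[
  t_j=\exp\bigl(q_j(\zeta)-2\pi i\,m_j\bigr)
\]
lies in $V(\Phi)$. Then $t$ is a generic point over $\bK$ of a coset contained in $V$. If this coset is a point, then $d=1$ and the coset is resonant.
\end{lemma}

\begin{proof}
Let $\Lambda'=\{\chi:t^\chi\in\bK\}$ and $\rho=s-\rk\Lambda'$. The smallest coset containing $t$ has dimension $\rho$. Let $\tau$ and $\mu$ be the transcendence degrees of $\bK(t)$ and $\bK(m)$ over $\bK$. Then $\tau\le\min\{\rho,s-2\}$ and $\mu\le d$. We must show that $\tau=\rho$.

Extend $q_j\mapsto m_j$ linearly to $\chi\mapsto m_\chi$. Since $e^\chi\notin\bK$ for $\chi\ne0$,
\begin{equation}
\label{E51}
  \text{$m_\chi$ is a nonconstant function of $\zeta$ for every nonzero $\chi\in\Lambda'$.}
\end{equation}

Complete $\zeta$ to a system of local coordinates, with derivations $\partial_1=\partial_\zeta,\partial_2,\dots,\partial_d$. They all preserve $\bK$, and all but the first kill it. Consider
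\[
  \omega_j=dt_j/t_j+2\pi i\,dm_j\in\Omega_{\Phi/\bK}.
\]
The Lie derivative of $\omega_j$ along $\partial_l$ is $d(\partial_lq_j)=0$. Differentiating relations of minimal support shows that the linear relations among the $\omega_j$ are spanned by relations with complex coefficients. Let $N\subseteq\Lambda\otimes\C$ be the space of the latter. Expanding a relation in a $\Q$-basis of its coefficients and using the fact quoted above, we get $N\subseteq\Lambda'\otimes\C$.

The forms $\omega_j$ vanish on $\partial_2,\dots,\partial_d$, whereas the $dm_j$ have rank $d-1$ on these derivations. All these forms lie in a space of dimension at most $\tau+\mu$. Hence
\begin{equation}
\label{E52}
  \tau+\mu\ge s-\dim N+d-1 .
\end{equation}
If $\Lambda'=0$, this gives $\tau\ge s-1$, which is false. So take a nonzero $\chi\in\Lambda'$. If $\chi\notin N$, then $\dim N\le s-\rho-1$. If $\chi\in N$, then $m_\chi\in\bK$, and $\mu\le d-1$ by \eqref{E51}. In both cases \eqref{E52} gives $\tau\ge\rho$.

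Finally, suppose that $\rho=0$. All the $m_j$ are then functions of $\zeta$, so $d=1$. The primitives $M_\chi=2\pi i\,m_\chi$ show that the coset is resonant.
\end{proof}

\subsection{Counting common zeros}
\label{S5.2}
For a proper closed subset $V\subset T$, choose defining equations. Let $N_V(r)$ count the points $z\in\Sigma$, with $r_0\le|z|\le r$, at which they hold for $t^\chi=e^{\chi(z)}$. Here $r_0$ is large. A different choice of $r_0$ or of the equations changes $N_V$ by $O(1)$.

We use two counting theorems.
\begin{enumerate}
\item[(C1)] Let $\cY\subseteq\R^s$ be definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ of \cite{vdDM}, and let $\varepsilon>0$. The integer points of $\cY$ of size at most $H$ are covered by $O(H^\varepsilon)$ \emph{blocks} contained in $\cY$, taken from finitely many definable families. Each block is a connected $C^1$ manifold contained in a real algebraic set of the same dimension and of bounded degree \cite[Theorem~3.6]{Pila}.
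\item[(C2)] An irreducible plane curve of degree $D\ge2$ has $O_{D,\varepsilon}(H^{1/D+\varepsilon})$ integer points in a square of side $H$ \cite{BP}.
\end{enumerate}

\begin{proposition}
\label{P5.1}
Let $V\subset T$ be closed of codimension at least two. Suppose that the lattice $\Lambda'$ of every resonant coset contained in $V$ satisfies $\rk(\Lambda'\cap\Lambda_k)\ge2$. Then $N_V(r)=O(r^{k/2+\varepsilon})$ for every $\varepsilon>0$.
\end{proposition}

\begin{proof}
We use induction on $s$ and then on $\dim V$, and may assume that $V$ is irreducible. If $V$ is stable under a nontrivial subtorus, we pass to the quotient torus. This preserves the hypothesis and $N_V$. So assume that it is not stable.

Let $V_1$ be the union of the positive-dimensional cosets in $V$. If a coset lies in $V$, then so does the larger coset whose lattice is the saturation of the span of those differences of exponents of the defining equations that lie in the original lattice. There are finitely many such lattices. Hence $V_1$ is a finite union of closed sets, each stable under a nontrivial subtorus. So $V_1\ne V$, and $N_{V_1}$ satisfies the required bound by induction.

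Choose the basis of $\Lambda$ so that it begins with a basis of $\Lambda_k$. Let $\cX$ consist of the pairs $(m,z)\in\R^s\times\Sigma$, with $|z|\ge r_0$, for which
\[
  0\le\im q_j(z)-2\pi m_j\le2\pi\qquad(1\le j\le s)
\]
and the equations of $V$ hold at $t=\exp(q(z)-2\pi i\,m)$. This set is definable in $\R_{\mathrm{an},\exp}$. Each point counted by $N_V(r)$ lifts to a pair with $m\in\Z^s$ and $m_j=O(r^{\deg q_j})$.

Substituting $t$ into one nonzero equation of $V$ gives a holomorphic function $P(z,m)$. For every $m$ it is not identically zero in $z$. So the fibres of $\cX\to\R^s$ are discrete, and hence finite. By cell decomposition, $\cX$ is a finite union of graphs of continuous definable maps $\zeta:\cY\to\Sigma$. Apply (C1) to each $\cY$. It suffices to bound uniformly the contribution of a block $\cB$ of dimension $d\ge1$.

On the closure of the subset of $\cB$ where $\zeta$ is locally constant, $\zeta$ takes a bounded number of values, by o-minimality. The closed subset where $t$ satisfies the equations of $V_1$ is accounted for by $N_{V_1}$. Let $\cB^\circ$ be the complement of these two closed subsets, and suppose that it is nonempty.

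The multiplicity $\nu$ of $\zeta(m)$ as a zero of $P(\,\cdot\,,m)$ is upper semicontinuous, so it is locally constant on a dense open set. There $\zeta$ extends holomorphically, by the implicit function theorem applied to $\partial_z^{\nu-1}P$. Consequently, at a dense set of points of $\cB^\circ$, the complexified germ of $\cB$ satisfies the hypotheses of Lemma~\ref{L5.1}. The resulting coset is a point, because $t\notin V_1$. Thus $d=1$, and $V$ contains a resonant coset with lattice $\Lambda$. By hypothesis, $q_1,q_2\in\Lambda_k$.

It follows that $\cB^\circ$ lies in a bounded number of irreducible algebraic curves of bounded degree. By \eqref{E51}, no nontrivial integer combination of $m_1$ and $m_2$ is constant on any of them. Project such a curve to the $(m_1,m_2)$-plane. The fibres have bounded size, and our integer points map into a square of side $O(r^k)$. If the image is a line, it contains at most one integer point. Otherwise (C2) gives the bound $O(r^{k/2+\varepsilon})$. Summing over the blocks completes the proof.
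\end{proof}

The next theorem is the precise form of Theorem~\ref{T1.3}.

\begin{theorem}
\label{T5.1}
Let $g\in\bK[e^{\Lambda_k}]$ be irreducible, and let $f\in\bK[e^\Lambda]$ not be divisible by $g$. Put $V=\{f=g=0\}$. Then either $g$ is a unit times $e^\chi-c$ with $c\in\C^\times$, or $N_V(r)=O(r^{k/2+\varepsilon})$ for every $\varepsilon>0$.
\end{theorem}

\begin{proof}
The set $V$ has codimension at least two. If the bound fails, Proposition~\ref{P5.1} gives a resonant coset in $V$ with $\rk(\Lambda'\cap\Lambda_k)\le1$. Its image in $\Spec\bK[e^{\Lambda_k}]$ is a coset with lattice $\Lambda'\cap\Lambda_k$, and $g$ vanishes on it. So this lattice has rank one. If $\chi$ generates it, then $g$ is a unit times $e^\chi-w_\chi$.

Since $\rk\Lambda'\ge2$, there is $\xi\in\Lambda'$ of degree greater than $k$. The logarithmic derivative of an algebraic function is $O(1/z)$. Hence $M_\xi'/M_\chi'$ is an element of $\bK$ that is unbounded at infinity, and so it is nonconstant. It is algebraic over $\C(M_\chi)$, because $M_\xi$ is. Therefore $M_\chi\in\bK$. Thus $\log w_\chi=\chi-M_\chi+\mathrm{const}$ is an algebraic function, which forces $w_\chi$ to be constant.
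\end{proof}

\subsection{Proofs of the division theorems}
\label{S5.3}

\begin{proof}[Proof of Theorem~\ref{T1.3}]
The elements $f$ and $g$ remain coprime over $\bK$. Each irreducible factor of $g$ lies, up to a unit, in $\bK[e^{\Lambda_k}]$, and none has the form $e^\chi-c$ with $c$ constant. Cover the plane by finitely many sectors and apply Theorem~\ref{T5.1} to each factor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.2}]
Suppose that $h$ is algebraic over the fraction field $L$ of the Picard--Vessiot ring $R=\C(z)[e^\Lambda]$. By Theorem~\ref{T1.1}, $h$ lies in a larger Picard--Vessiot field. It is fixed by the identity component of the Galois group of that field over $L$. By (P2), it therefore lies in the function field of a finite \'etale cover of the torus $\Spec R$. After replacing $\Lambda$ by $\frac1N\Lambda$, we have $h\in\bK(e^\Lambda)$.

Write $h=f/g$ in lowest terms, with one coefficient of $g$ equal to $1$. Since $h$ is single-valued, all the coefficients are invariant under analytic continuation. So $f,g\in\C(z)[e^\Lambda]$.

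Let $g_1$ be an irreducible factor of $g$ over $\bK$, normalized to have $0$ among its exponents. Let $k\ge1$ be the largest degree of an exponent of $g_1$. Then $I_{g_1}$ is not harmonic, so $\Delta I_{g_1}$ has mass on some ray. Take $\Sigma$ to contain this ray in its interior. The proof of Lemma~\ref{L3.1}$(a)$ shows that $g_1$ has at least a constant times $r^k$ zeros in $\Sigma$ with $|z|\le r$. Their multiplicities are bounded, since $g_1$ is holonomic.

As $h$ is entire, all these zeros of large modulus are zeros of $f$. By Theorem~\ref{T5.1}, $g_1$ is a unit times $e^\chi-c$, and hence a unit times $\sin\frac{\chi-\log c}{2i}$. Multiplying these factors and clearing rational denominators gives the stated form.
\end{proof}

\section{Examples}
\label{S6}

The examples below show that the main hypotheses and the exponent in Theorem~\ref{T1.3} cannot be improved.

\begin{example}
\label{Ex6.1}
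The function \eqref{E11} is entire, since the square of an integer is an integer. It belongs to the fraction field of the Picard--Vessiot ring $\C(z)[e^{\pm\pi iz},e^{\pm\pi iz^2}]$. It does not belong to the ring, since its numerator and denominator involve different variables. By (P1), it is not holonomic. So the sines in Theorem~\ref{T1.2} are necessary, as is the exclusion of the factors $e^q-c$ in Theorem~\ref{T1.3}.
\end{example}

\begin{example}
\label{Ex6.2}
Let $k=2l$, and put
\[
  f=e^{2\pi iz^l}-1,\qquad g=e^{2\pi iz^{2l}}-1+z\,\bigl(e^{2\pi iz^l}-1\bigr).
\]
Then $g$ is an irreducible trinomial and is coprime to $f$. Every $z$ with $z^l\in\Z$ is a common zero. The number of such points in $|z|\le r$ has order $r^{k/2}$.
\end{example}

\begin{example}
\label{Ex6.3}
In Theorem~\ref{T1.1}, it is not enough for $h$ to be holomorphic on the universal cover of $X$. Take $X=\C\setminus\{0,1\}$ and $f={}_2F_1(\frac12,\frac12;1;z)$. Every branch of $f$ is a nonzero period of an elliptic curve, so $\sqrt f$ is holomorphic on the universal cover. The Picard--Vessiot ring is $\C(z)\otimes\C[\mathrm{SL}_2]$, and $f$ is a matrix entry, hence a prime element. By (P2), it does not become a square in any larger Picard--Vessiot ring. Thus $\sqrt f$ is not holonomic.
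\end{example}

\begin{remark}
Theorems~\ref{T1.1} and~\ref{T1.2} suggest a question that we leave open. Does every entire quotient of holonomic functions become holonomic after multiplication by finitely many sines of nonconstant algebraic functions? The proof of Proposition~\ref{P5.1} uses the definability of the coefficients. This is not available for sums of divergent series when a ray of zeros is also a singular direction.
\end{remark}

\end{document}
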